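\documentclass[a4paper]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}
\usepackage{fullpage}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BT}{\mathbb{T}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fO}{\mathfrak{O}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\ad}{\mathrm{ad}^0}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\rank}{\mathrm{rank}}
\newcommand{\corank}{\mathrm{corank}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\ov}{\overline}
\newcommand{\ra}{\rightarrow}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
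\font\cyr=wncyr10
\newcommand{\Sha}{\hbox{\cyr X}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{A $p$-converse for ring class twists and Goldfeld's conjecture over CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be an imaginary quadratic field, or any CM field whose maximal real subfield $F$ is abelian over $\BQ$. Let $E$ be a modular elliptic curve over $F$ with good ordinary reduction above $2$ and $\Gal(K(E[2])/K)\simeq S_3$. We prove that
$$
\ord_{s=1}L(s,E^{(t)}_{/K})=\rank_{\BZ}E^{(t)}(K)\in\{0,1\}
$$
for $100\%$ of $t\in K^\times/(K^\times)^2$. This is the density form of Goldfeld's conjecture over $K$, in both parities. It follows from Smith's theorem on $2^\infty$-Selmer groups and a $p$-converse in ranks zero and one for twists by ring class characters, in which $p$ may equal $2$ and may ramify in the CM extension.
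\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\noindent Burungale and Tian \cite{BT} proved the rank zero $p$-converse for CM elliptic curves at every prime. They deduced the even half of Goldfeld's conjecture for the congruent number curve, and a partial result for CM curves over imaginary quadratic fields. A proof of the conjecture for all elliptic curves over $\BQ$ has since been announced by OpenAI \cite{OA2} (see also \cite{BT2}). Here we treat both parities over imaginary quadratic and cyclotomic fields.

\subsubsection{$p$-converse}
Let $F$ be a totally real field and $M$ a CM quadratic extension. A ring class character is a finite order Hecke character $\psi$ over $M$ which is trivial on the ideles of $F$. For a modular elliptic curve $E_{/F}$, the $L$-function $L(s,E_{/M},\psi)$ has root number $\pm1$. Its order at $s=1$ is conjectured to be the dimension of the Bloch--Kato Selmer group $H^1_{\rm f}(M,V_pE\otimes\psi)$.

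\begin{thm}\label{ThmA}
Let $E_{/F}$ be a modular elliptic curve without CM, with good ordinary reduction above a prime $p$. Assume Leopoldt's conjecture for $F$ and $p$.\footnote{By Brumer's theorem it holds if $F$ is abelian over $\BQ$.} Let $r\in\{0,1\}$ be such that $L(s,E_{/M},\psi)$ has root number $(-1)^r$. If $r=1$, suppose that $\psi^2\neq1$ and $M\not\subset F(E[p^\infty])$. Then
$$
\dim H^1_{\rm f}(M,V_pE\otimes\psi)=r\implies \ord_{s=1}L(s,E_{/M},\psi)=r.
$$
\end{thm}

There is no condition on $E[p]$, on the conductors of $E$ and $\psi$, or on the splitting of $p$ in $M$, and $p=2$ is allowed. For trivial $\psi$ and odd $p$, converse theorems for non-CM curves go back to Skinner--Urban \cite{SU2}, Skinner \cite{Sk} and Zhang \cite{Zh}. The converse announced in \cite{OA1}, \cite{OA2} holds at every prime for elliptic curves over $\BQ$. These results do not cover the case needed below, in which $p=2$ and $\psi$ has order four.

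\subsubsection{Goldfeld's conjecture}
Let $E$ be an elliptic curve over a number field $K$. Order the classes $t\in K^\times/(K^\times)^2$ by the product of the norms of the primes ramified in $K(\sqrt t)$. Goldfeld's conjecture over $K$, in its density form, says that almost every twist $E^{(t)}$ has the least analytic rank allowed by its root number (cf.~\cite[Conj.~7.12]{KMR}). Our main theorem establishes it for a class of curves over CM fields.

\begin{thm}\label{ThmB}
Let $K$ be a CM field whose maximal real subfield $F$ is abelian over $\BQ$. Let $E_{/F}$ be a modular elliptic curve with good ordinary reduction above $2$, such that $\Gal(K(E[2])/K)\simeq S_3$. Then for a density one subset of $t\in K^\times/(K^\times)^2$,
$$
\ord_{s=1}L(s,E^{(t)}_{/K})=\rank_\BZ E^{(t)}(K)\in\{0,1\},\qquad \#\Sha(E^{(t)}_{/K})[2^\infty]<\infty .
$$
\end{thm}

For example, the theorem applies to $y^2+xy+y=x^3-x^2$, of conductor $53$, over every imaginary abelian field not containing $\sqrt{-53}$. Each of the two ranks then occurs for a positive proportion of the twists (Remark \ref{last}).

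The inequality $\rank_\BZ E^{(t)}(K)\le1$ for almost all $t$ is due to Smith \cite{Sm}. The theorem adds the non-vanishing of $L$-values and derivatives, and a point of infinite order on almost every twist of root number $-1$. Only a density zero subset of the twists comes from $F$. The closest earlier analytic result is \cite[Prop.~1.3]{BT}, which gives analytic rank zero for at least $50\%$ of the twists of certain CM curves over their CM field.

We do not treat curves which are not defined over $F$, or other reduction types above $2$.

\subsubsection{About the proofs}
The first step is Hecke's classical observation that the two-dimensional representation of the dihedral group of order eight is induced from each of its three subgroups of index two. It identifies the $L$-function and the Selmer group of $E^{(t)}_{/K}$ with those of a twist of $E$ by a ring class character of order four, over a CM extension $M/F$ depending on $t$. Heegner points are thus available. The price is that we have no control of $M$ and $\psi$ at $2$ or at the bad primes.

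Theorem \ref{ThmA} rests on a converse at every $p$-adic character in the definite setting (Theorem \ref{zero}): a zero of the anticyclotomic $p$-adic $L$-function produces a Selmer class. We construct an ordinary $p$-adic family of theta lifts from a definite $U(2)$ to $U(2,2)$. Its singular Fourier coefficients are toric periods, while a suitable non-singular coefficient is close to a value of the form being lifted. At a zero, the lift is therefore a non-zero $p$-adic cusp form, and Ribet's lattice argument applies.

The use of non-tempered forms to construct Selmer classes is due to Skinner--Urban \cite{SU1} and Bella\"iche--Chenevier \cite{BC}. A theta lift whose constant term is a toric period also appears in \cite{OA1}, on $U(3,1)$ and for odd split $p$ (see the exposition \cite{BT3}). On $U(2,2)$ no auxiliary non-vanishing theorem is needed.

In rank one we change the sign by raising the level, following Bertolini--Darmon \cite{BD}, Zhang \cite{Zh} and Sweeting \cite{Sw}. Suppose that the Heegner point is torsion. By the method of Khare--Ramakrishna \cite{KR} we find newforms of sign $+1$ converging to that of $E$. Their $p$-adic $L$-functions converge to a power series which vanishes at $\psi$, and which is non-zero by an argument of Cornut \cite{Co}. So these $p$-adic $L$-functions have exact zeros near $\psi$. The Selmer groups vanish at those zeros, contrary to Theorem \ref{zero}.

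\subsubsection{Organisation}
Section \ref{s:zero} proves the converse in the definite setting. Section \ref{s:LR} carries out the level raising. Theorems \ref{ThmA} and \ref{ThmB} are deduced in Section \ref{s:main}.

\section{Zeros of toric measures}\label{s:zero}
This section is devoted to Theorem \ref{zero}.

\subsubsection{Notation}
Fix an isomorphism $\BC\simeq\ov{\BQ}_p$. Let $L/\BQ_p$ be a sufficiently large finite extension, with integer ring $\cO$. The cyclotomic character $\epsilon$ has Hodge--Tate weight $1$, and uniformisers correspond to geometric Frobenius elements.

Let $d=[F:\BQ]$, let $\fd$ be the different of $F$, and let $\BA$ be its ring of finite adeles. Put $F_p=F\otimes\BQ_p$, $\fo=\cO_F\otimes\BZ_p$ and $\fO=\cO_M\otimes\BZ_p=\fo[\theta]$, and let $\beta=\theta-\bar\theta$. Let $C$ be the torus $M^\times/F^\times$ over $F$, and $[C]=C(F)\backslash C(\BA)$. We write
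$$
u(c)=\mat1c01,\qquad u^-(c)=\mat10c1,\qquad \eta_z=\mat100z .
$$

\subsection{Toric measures}\label{ss:toric}
\subsubsection{Setup}
Let $B\supset M$ be a totally definite quaternion algebra over $F$, split above $p$. Identify $B_p$ with $\mathrm{End}_{F_p}(M_p)=M_2(F_p)$ by the basis $(1,\theta)$. A smooth function $\varphi$ on $B^\times\BA^\times\backslash B_\BA^\times$ is \emph{ordinary} if it is fixed by the lower triangular Iwahori subgroup at $p$ and
\begin{equation}\label{ordy}
\sum_{c\in\fo/z}\varphi(b\,u^-(c)\eta_z)=\alpha(z)\varphi(b)\qquad(z\in\fo\cap F_p^\times)
\end{equation}
for an unramified character $\alpha:F_p^\times\ra\cO^\times$.

For $z\in p\fo\cap F_p^\times$, put $\varphi_z(b)=\alpha(z)^{-1}\varphi(b\eta_z)$ and $I_z=\{b\in\GL_2(\fo):b_{21}\in z\fo\}$. Then $\varphi_z$ is fixed by $I_z$, and it is the trace of $\varphi_{z'}$ when $z\mid z'$. The group $(\fo+z\fO)^\times$ acts transitively on $I_z/I_{z'}$. So for a locally constant function $\chi$ on $[C]$,
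$$
P(\varphi,\chi)=\#(\fo/z)\int_{[C]}\chi(a)\varphi_z(a)\,da
$$
is independent of $z$, once $z$ is sufficiently divisible. On functions of a fixed level away from $p$ this is a bounded measure. Hence $P(\varphi,\chi)$ is defined for every continuous character $\chi:[C]\ra\cO^\times$ with finite ramification. We abbreviate $\varphi_{p^m},I_{p^m}$ to $\varphi_m,I_m$.

\subsubsection{The converse}
Fix such a character $\chi$. Let $\varphi\neq0$ be an ordinary $\cO$-valued form in an infinite-dimensional automorphic representation $\pi$. Let $V$ be the associated Galois representation, with determinant $\epsilon$, and put $W=V|_{G_M}\otimes\chi$. At $w\mid p$ the representation $W$ has a subcharacter $W^+=\epsilon(\alpha\circ\Nm)\chi$, with quotient $W^-=(\alpha\circ\Nm)^{-1}\chi$.

Let $S$ be the union of the places above $p$ and a finite set $\Sigma$ of other finite places of $F$. We require that outside $S$ the extension $M/\BQ$, the algebra $B$ and the character $\chi$ be unramified, and that $\varphi$ be fixed there by the units of a maximal order $\cO_B\supset\cO_M$. We also require that $\Sigma$ generate the narrow class group and contain a place split in $M$. Put
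$$
\Sel(W)=\ker\Big(H^1(G_{M,S},W)\ra\prod_{w\mid p}H^1(M_w,W^-)\Big).
$$
Consider the following hypotheses.
\begin{itemize}
\item[(H1)] $W$ is absolutely irreducible, and $H^0(M_w,W)=0$ for $w$ above $\Sigma$.
\item[(H2)] $\Hom_{C(F_v)}(\pi_v\otimes\chi_v,1)\neq0$ for $v\in\Sigma$.
\item[(H3)] For each $w\mid p$ the characters $W^+,W^-,\epsilon,1$ of $M_w^\times$ are distinct. Among the characters of $M_p^\times$ obtained by choosing one of these four at each $w$, the choices $(W^+)_w$ and $(1)_w$ are determined by their restrictions to $\BQ_p^\times$.
\end{itemize}

\begin{thm}\label{zero}
Assume (H1)--(H3) and Leopoldt's conjecture for $F$ and $p$. If $P(\varphi',\chi)=0$ for every prime-to-$p$ translate $\varphi'$ of $\varphi$, then $\Sel(W)\neq0$.
\end{thm}

Complex conjugation exchanges $V\otimes\chi$ and $V\otimes\chi^{-1}$, and preserves (H1), (H3) and the conclusion. So we need not distinguish the two Galois representations below.

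\subsection{Hermitian modular forms}
\subsubsection{Fourier expansions}
Let $G=U(2,2)$ be the quasi-split unitary group for $M/F$. Its Siegel parabolic consists of the elements $n(b)m(a)$, with $b$ hermitian and $a\in\GL_2(M)$. A form of weight $\kappa$ is a holomorphic automorphic form with automorphy factor $(\det(cZ+d)^2/\det\gamma)^\kappa$ at each real place. Equivalently, it is a section of $\omega^\kappa$, where $\omega$ is the Hodge line bundle.

Its Fourier coefficients $a(T,g)$, for $T\geq0$ hermitian and $g\in G(\BA)$, satisfy
$$
a(T,m(\gamma)g)=\Nm_{M/\BQ}(\det\gamma)^{-\kappa}a(\gamma^*T\gamma,g)\qquad(\gamma\in\GL_2(M)).
$$
By the \emph{expansion} of a form we mean the coefficients with $g\in G(\BA^p)$. They determine the form.

The level is hyperspecial outside $S$, and a small principal congruence subgroup $K_v$ at $v\in\Sigma$. At $p$ it is the group $K_p(m)$ of block matrices in
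$\mat{\fO}{\fd^{-1}\fO}{p^m\fd\fO}{\fO}$
whose upper left block $a$ has $a_{21}\in p^m\fO$ and $a_{11}\in\fo+p^m\fO$.

\subsubsection{Hecke operators}
We use the spherical Hecke operators at the places outside $S$ which split in $M$, and the following operators at $S$. All of them commute.

Let $t_1=\mathrm{diag}(p,1)$ and $t_2=\mathrm{diag}(p,p)$, and put $U_i=p^{id(2\kappa-4)}[K_p(m)m(t_i)K_p(m)]$. On expansions,
\begin{equation}\label{Ui}
(U_ia)(T,g)=1_\Lambda(T)\sum_\gamma a(\gamma^*T\gamma,m(\gamma)^{-1}g).
\end{equation}
Here $\Lambda=\{T:T_{11},T_{22}\in\fo,\ T_{12}\in\beta^{-1}\fO\}$ and $m(\gamma)$ is viewed in $G(\BA^p)$. For $i=1$, $\gamma$ runs over $\mat pn01$ with $n\in\cO_M/p$; for $i=2$, $\gamma=t_2$. The formula does not depend on $\kappa$.

Let $N$ be the unipotent radical of the Klingen parabolic. For $v\in\Sigma$ and integral $z\in M_v^\times$, let $\delta_v(z)$ be $|z|_M^{-1}$ times the average, over $n\in N(F_v)\cap K_v$, of translation by $n\,m(\mathrm{diag}(z,1))$. All these operators preserve $p$-integrality of expansions.

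Consider a system of eigenvalues in weight $\kappa$ in which the $U_i$ and $\delta_v(z)$ are $p$-adic units. It defines characters $\delta_v$ of $M_v^\times$, and characters $\delta_1,\delta_2$ of $\BQ_p^\times$ by
$$
\delta_1(p)=U_1,\qquad \delta_1\delta_2(p)=U_2,\qquad \delta_i(z)=z^{2d(\kappa+1-i)}\quad(z\in\BZ_p^\times).
$$

\begin{prop}\label{gal}
Let $y$ be such a system, occurring in cusp forms of weight $\kappa\geq3$. There is a semisimple representation $r_y:G_{M,S}\ra\GL_4(\ov{\BQ}_p)$ attached to its spherical eigenvalues. It satisfies $r_y^c\simeq r_y^\vee(1)$ and is de Rham with weights $\kappa,\kappa-1,2-\kappa,1-\kappa$. Moreover:
\begin{itemize}
\item[(1)] At each $w\mid p$ it has a stable full flag. The successive characters $\delta_{i,w}$ have these weights in this order, and $\prod_w\delta_{i,w}|_{\BQ_p^\times}=\delta_i$ for $i=1,2$.
\item[(2)] Either $\delta_{1,w}=\epsilon\delta_{2,w}$ for some $w\mid p$, or the following holds: $r_y$ is pure of weight $-1$, and at each $w\mid v\in\Sigma$ it has a stable line with character $\delta_v|_{M_w^\times}$.
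\end{itemize}
\end{prop}
\begin{proof}
Let $\Pi$ be a cuspidal representation giving $y$. By \cite{Mok} it has a global Arthur parameter.\footnote{We use the endoscopic classification as published. See \cite{AGIKMS} for a discussion of its foundations.} Let $r_y$ be the Galois representation of the base change of $\Pi$ twisted by $|\cdot|^{1/2}$. It satisfies local-global compatibility at all places \cite{Ca}, and its weights are read off from the infinitesimal character.

We use two local facts \cite{Moe1}, \cite{Moe2}. First, the cuspidal support of a member of a local Arthur packet gives the semisimplified Weil group representation of the parameter. Second, let $\mu$ be a character of $\GL_1$ in the normalised Klingen Jacquet module of a tempered representation with parameter $\bigoplus\rho_j\boxtimes S_{a_j}$. Then $\mu=\rho_j|\cdot|^{(a_j-1)/2}$ for some $j$, so $\mu$ occurs in the kernel of monodromy.

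The eigenvalues $U_i$ come from a character $(\mu_1,\mu_2)$ in the normalised Borel Jacquet module of $\Pi_p$, with $\mu_i$ trivial on $\BZ_p^\times$. The modulus character is $|a_1|_M^3|a_2|_M$. So $\delta_i$ is the restriction to $\BQ_p^\times$ of $\mu_i|\cdot|^{1/2}\Nm^{\kappa+1-i}$. At each $w\mid p$ the Newton polygon lies above the Hodge polygon. Since $U_1$ and $U_2$ are units, the polygons meet at the first two vertices, and by polarisation at the third. This gives (1).

If the Arthur $\mathrm{SL}_2$ is non-trivial, then $r_y$ has constituents $\xi$ and $\xi(1)$. Only the first two and the last two weights are consecutive. Using polarisation we get $\delta_{1,w}=\epsilon\delta_{2,w}$ for some $w$. Otherwise $r_y$ is pure and $\Pi$ is tempered at the finite places \cite{Ca}. Then $\delta_v=\mu|\cdot|^{1/2}$ with $\mu$ as in the second fact, which gives the stable line.
\end{proof}

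\subsubsection{Lifting cusp forms}
The next statement is the usual lifting argument of Hida theory (cf.~\cite[\S6]{HLTT}).

\begin{prop}\label{lift}
Let $f$ be a form of weight $1$ with $p$-integral expansion, such that $a(T,g)\equiv0\bmod p^n$ for singular $T$. Then its expansion is congruent modulo $p^n$ to that of a cusp form of the same level and of some weight $\kappa\geq3$ with $\kappa\equiv1\bmod(p-1)p^n$.
\end{prop}
\begin{proof}
We treat one connected component at a time, viewing it in the PEL Shimura variety of the similitude group. We use the following results of Lan \cite[Ch.~3, 5, 6 and \S8.2]{La}, which allow $p$ to ramify. They hold over the integers of a finite extension of $\BQ_p$.
\begin{itemize}
\item[(a)] The minimal compactification has a flat projective model $X^*$ on which $\omega$ is ample.
\item[(b)] The ordinary locus $Y^*$ for the level $K_p(m)$ is open in $X^*$. Its special fibre is a union of connected components of the non-vanishing locus of the Hasse invariant, and so is affine.
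\item[(c)] There is a proper map $j:Y\ra Y^*$ from a smooth partial toroidal compactification, whose boundary $D$ has relative normal crossings. One has $j_*\cO_Y=\cO_{Y^*}$ and $R^1j_*\cO_Y(-D)=0$.
\end{itemize}
The zero-dimensional cusps on the special fibre of $Y^*$ are represented by elements $g$ with $g_p$ in the integral Siegel parabolic. By weak approximation in that parabolic, the $q$-expansions there are given by the expansion of $f$.

The other boundary strata are ordinary loci for $U(1,1)$. By the Serre tensor construction they are covered by Igusa varieties over Hilbert modular varieties. So each of their components has a zero-dimensional cusp in its closure.

Replace $f$ by $0$ on those components of the $p$-adic completion of $Y$ which do not meet $D$. By the $q$-expansion principle $f$ is integral on the others, and vanishes modulo $p^n$ on $D$. Let $J$ be the ideal sheaf of the boundary of $X^*$. By (c), $f$ gives a section of $J\omega/p^n$ on $Y^*$.

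Extend this section by zero to the whole non-vanishing locus of the Hasse invariant. The $(p^nk)$-th power of that invariant is defined modulo $p^n$ and has expansion $1$. For large $k$, its product with our section extends to $X^*$. It then lifts to a section of $J\omega^\kappa$ by Serre vanishing.
\end{proof}

\subsection{A family of theta lifts}
\subsubsection{Construction}
View $B$ as a hermitian space over $M$ by left multiplication, with $\langle x,x\rangle=\Nm(x)$. Its unitary group $H$ consists of the pairs $h=(a,b)\in M^\times\times B^\times$ of equal norm, modulo $F^\times$. The action is $hx=axb^{-1}$. For $X=(x_1,x_2)\in B^2$, let $T(X)$ be the Gram matrix.

We use the Weil representation $\Omega$ of $G\times H$ with trivial splitting characters. Thus $\Omega(m(a))\phi(X)=|\det a|_M\phi(Xa)$, and $n(b)$ acts through the additive character of $\tr(bT(X))$.

For $x\in B_p$ put $x'=x(1)$ and $x''=x(\theta)$. This identifies $B_p$ with $M_p^2$, and
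$$
\langle x,y\rangle=(\bar x'y''-\bar x''y')/\beta .
$$
Let $\cS=\{X\in(\fO^2)^2:x_1'\in\fO^\times\}$.

Let $\tau$ be the span of the $B_\Sigma^\times$-translates of $\varphi$, on which $(a,b)\in H_\Sigma$ acts by $\chi(a)\pi(b)$. Let $\xi=\phi_\Sigma\otimes\varphi'$ be a $\tau$-valued Schwartz function on $B_\Sigma^2$. Let $\phi^p$ be the product of $\phi_\Sigma$ with the characteristic function of $\cO_B^2$ outside $S$. For a locally constant function $\nu$ on $[C]$ and large $m$, put
\begin{equation}\label{coef}
a(T,g)=p^{dm}\int_{H(F)\backslash H(\BA)}\sum_{T(X)=T}(\Omega(g)\phi^p)(h^{-1}X)\,1_\cS(h^{-1}X)\,\nu\big(a\cdot(h^{-1}x_1)'\big)\,\varphi'_m(b)\,dh .
\end{equation}
Call this collection $\Theta(\nu,\xi)$, and extend it linearly in $\xi$.

If $\nu$ is a character, this is the expansion of the theta lift of $\nu(a)\varphi'_m(b)$. The Schwartz function is Gaussian at infinity and is $\phi_\nu=\nu(x_1')1_\cS$ at $p$. So for every $\nu$ it is the expansion of a form of weight $1$ and some level $K_p(m')$.

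The integrand is invariant under the pairs with $a\in\fO^\times$ and $b\in I_m$, a group of volume proportional to $p^{-dm}$. As in \S\ref{ss:toric}, \eqref{coef} is therefore independent of $m$. On functions $\nu$ of fixed level away from $p$, it is a measure bounded uniformly in $T$ and $g$. Hence $\Theta(\chi,\xi)$ is defined, and is a uniform limit of expansions of forms of weight $1$.

\begin{prop}\label{theta}
\begin{itemize}
\item[(1)] $\Theta(\chi,\xi)$ has the spherical eigenvalues of $W\oplus1\oplus\epsilon$. Both $U_1$ and $U_2$ act on it by $\alpha(p)^2$.
\item[(2)] Each singular coefficient of $\Theta(\chi,\xi)$ is a linear combination of values $P(\varphi'',\chi)$, with $\varphi''$ a prime-to-$p$ translate of $\varphi$.
\item[(3)] Assume (H2). For suitable $K_v$ and $\xi$ fixed by them, $\Theta(\chi,\xi)$ is non-zero and is fixed by all the $\delta_v(z)$.
\end{itemize}
\end{prop}
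\begin{proof}
Parts (1) and (2) will be identities of measures, so for them we may suppose that $\chi$ has finite order.

(1) The spherical eigenvalues are given by the unramified theta correspondence from $\GL_2$ to $\GL_4$, which adjoins $|\cdot|^{\pm1/2}$ to the parameter. The operator $U_i$ replaces $\phi_\chi$ by $1_\Lambda(T(X))\sum_\gamma\phi_\chi(X\gamma)$. We claim that for both $i$ this equals
\begin{equation}\label{local}
\sum_{c\in\fo/p^2}\phi_\chi(x_1b_c,x_2b_c),\qquad b_c=u(c)\,\mathrm{diag}(p,p^{-1}).
\end{equation}

Let $X$ be in the support of the first function. Then $px_1'$ is a unit, and $px_1''$ and $px_2'$ are integral. The condition $\langle x_1,x_1\rangle\in\fo$ says that $x_1''/x_1'\in\fo+p^2\fO$. So there is a unique $c\in\fo/p^2$ with $x_1''+cx_1'\in p\fO$. The condition $\langle x_1,x_2\rangle\in\beta^{-1}\fO$ then gives $x_2''+cx_2'\in p\fO$. Thus $(x_1b_c,x_2b_c)\in\cS$.

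Conversely, for such an $X$ we have $T(X)\in\Lambda$, and exactly one $\gamma$ contributes. Both functions then take the value $\chi(px_1')$. This proves the claim.

Now substitute $b\mapsto bb_c^{-1}$ in the theta integral. Since $\varphi'_m(bb_c^{-1})=\alpha(p)^2\varphi'_{m+2}(b)$ and \eqref{local} has $p^{2d}$ terms, the eigenvalue is $\alpha(p)^2$.

(2) For singular $T$, only pairs $X=(x_1,\lambda x_1)$ with $x_1\in B^\times$ contribute. Here $\lambda\in M$ and $t=\Nm(x_1)$ depend only on $T$. Put $y=h^{-1}x_1$, so that $\varphi'_m(b)=\varphi'_m(ay)$. Up to a constant, \eqref{coef} unfolds to
$$
\int_{y\in B_\BA,\ \Nm(y)=t}(\Omega(g)\phi^p)(y,\lambda y)\,1_\cS(y,\lambda y)\,\Big(\chi(y')\,p^{dm}\int_{[C]}\chi(a)\varphi'_m(ay)\,da\Big)dy .
$$
On the support we have $t\in\fo$ and $y_p\in y'\eta_tI_m$. So the bracket is a multiple of $P(y^p\varphi',\chi)$ by a constant depending only on $t$. The integral is a finite sum.

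(3) Let $X$ be an $M$-basis of $B$ which is $p$-adically close to $((1,0),(0,1))$. Choose $\gamma\in\GL_2(M\otimes_F\BA^S)$ such that $X\gamma$ is a basis of $\cO_B$ outside $S$. The coefficient at $T(X)$ and $g_\Sigma m(\gamma)$ unfolds to an integral over $H(\BA)$.

Outside $S$ the integrand is supported on the stabiliser of $\cO_B$. At $p$ it is supported on the pairs with $a\in\fO^\times$, $b\in\GL_2(\fo)$ and $b_{11}\in\fo^\times$. So the coefficient is a non-zero constant times $\ell_X(O_{\Omega(g_\Sigma)\xi}(X))$, where
$$
O_\xi(Y)=\int_{H_\Sigma}\tau(h)\xi(h^{-1}Y)\,dh,\qquad
\ell_X(\varphi')=\lim_m\sum_{z\in\fo/p^m}\chi(x_1'+x_1''z)\,\varphi'_m(u^-(z)).
$$
As $x_1\ra(1,0)$, we have $\ell_X(\varphi')\ra\varphi'(1)$ by \eqref{ordy}. By strong approximation and the choice of $\Sigma$, some $\varphi'\in\tau$ has $\varphi'(1)\neq0$. Fix $X$ with $\ell_X\neq0$.

Let $\tau^0\neq\tau$ be the largest $H_\Sigma$-subrepresentation in the kernel of $\ell_X$. The representation $\tau$ is semisimple, and the similitude group permutes its constituents transitively. The stabiliser of $1\in B$ in $H$ is $C$. So by (H2) there are $y\in B_\Sigma^\times$ and a non-zero functional $\lambda$ on $\tau/\tau^0$ invariant under the stabiliser $H_y$ of $y$ in $H_\Sigma$. Define the non-zero functional
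$$
I(\xi)=\int_{H_y\backslash H_\Sigma}\lambda\big(\tau(h)\xi(0,h^{-1}y)\big)\,dh .
$$

We claim that $\Theta(\chi,\xi)=0$ implies $I(\xi)=0$. Letting $g_\Sigma$ run over the Siegel Levi, we get $\ell_X(O_\xi(Y))=0$ for every basis $Y$ of $B_\Sigma$. Since $O_\xi(hY)=\tau(h)O_\xi(Y)$, it follows that $O_\xi(Y)\in\tau^0$.

Let $y^\perp$ span the orthogonal complement of $y$. The group $H_y$ acts on this line as the group $M^1_\Sigma$ of scalars of norm one. So for $t\in F_\Sigma^\times$,
$$
0=\lambda(O_\xi(ty^\perp,y))=\int_{H_y\backslash H_\Sigma}\int_{M^1_\Sigma}\lambda\big(\tau(h)\xi(ts\,h^{-1}y^\perp,h^{-1}y)\big)\,ds\,dh .
$$
The outer integral is over a fixed compact set. Let $f$ be a Schwartz function on $M_v$ and let $t_v$ be small. If $v$ is non-split, then $\int_{M_v^1}f(t_vs)ds$ is a fixed non-zero multiple of $f(0)$. If $v$ is split, it is a fixed non-zero multiple of $v(t_v)f(0)$, plus a term independent of $t_v$. So for small $t$ the right side is a polynomial in the $v(t_v)$ whose top coefficient is a non-zero multiple of $I(\xi)$. The claim follows.

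Thus $I$ is a non-zero functional on the $G(F_\Sigma)$-module formed by the $\Theta(\chi,\xi)$. It depends only on the restriction of $\xi$ to $x_1=0$. So it is invariant under $N(F_\Sigma)$, and it transforms by $|z|_M$ under $m(\mathrm{diag}(z,1))$. Hence $I\circ\delta_v(z)=I$.

The module is a quotient of $(\Omega_\Sigma\otimes\tau)_{H_\Sigma}$, and so has finite length \cite{MVW}. Take the $K_v$ so small that $I$ is non-zero on its finite-dimensional space of invariants. That space contains the required eigenvector.
\end{proof}

\subsection{Construction of a Selmer class}
\begin{proof}[Proof of Theorem \ref{zero}]
Let $\Theta$ be as in Proposition \ref{theta} (3), scaled to be integral. Its singular coefficients vanish. Approximate $\chi$ by locally constant functions and apply Proposition \ref{lift}. For each $n$ we get a cusp form $f_n$ of weight $\kappa_n\equiv1\bmod(p-1)p^n$ whose expansion is $\Theta$ modulo $p^n$.

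\emph{A family through $\Theta$.} Consider the determinant of $W\oplus1\oplus\epsilon$, together with the characters $\delta_1,\delta_2,\delta_v$ of $\Theta$. Let $R$ be the universal deformation ring of their reductions. It is Noetherian \cite{Ch}, and $\Theta$ defines a point $x:R\ra\cO$.

Project $f_n$ to the corresponding local component of the Hecke algebra. By Proposition \ref{gal} and the Chebotarev theorem, $R$ acts on this component. It acts on $f_n$ modulo $p^n$ through $x$.

Suppose that $s\in R$ vanishes at all the cuspidal eigensystems $y$ which occur. Jacquet modules of irreducible representations have bounded length. So a fixed power $s^e$ kills every $f_n$, and therefore $x(s)=0$. Hence $x$ lies on an irreducible closed subset $\mathrm{Spec}\,R'$ in which such points $y$ are dense. It is not the generic point, as $x$ has weight $1$.

Let $r$ be the semisimple representation at the generic point, over a sufficiently large finite extension $\mathcal K$ of the fraction field of $R'$. It spreads out and specialises to $r_y$ for $y$ in a dense open set. The existence of a stable flag whose characters satisfy given equations is a closed condition. So $r$ has flags satisfying the identities in Proposition \ref{gal} (1).

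Choose a discrete valuation ring of $\mathcal K$ dominating the local ring of $x$, and complete it. The reduction $\bar r$ of any stable lattice has constituents $W$, $1$ and $\epsilon$, and it inherits the flags. By Proposition \ref{theta} (1) and (H3), the first two characters of these flags reduce to $W^+$ and $1$ at every $w\mid p$.

The points $y$ in the first case of Proposition \ref{gal} (2) are not dense. Otherwise we could also impose $\delta_{1,w}=\epsilon\delta_{2,w}$ on the flags of $r$, and obtain $W^+=\epsilon$. So the points in the second case are dense. Since $\delta_v=1$ at $x$, the reduction $\bar r$ has a non-zero $G_{M_w}$-invariant vector for each $w$ above $\Sigma$.

\emph{The extension.} Let $r'$ be the irreducible summand of $r$ whose reduction contains $1$. Suppose that $r'$ is a character. Then $(r'^c)^{-1}\epsilon$ is another summand. At a point $y$ pure of weight $-1$ the two have the same Hodge--Tate weights, whereas the weights of $r_y$ are distinct. So $\dim r'>1$.

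By Ribet's lemma (cf.~\cite[Ch.~1]{BC}), $r'$ has a lattice whose reduction has $1$ as its only irreducible quotient. Add lattices in the other summands. Then $\bar r$ has as a quotient a non-split extension
$$
0\ra A\ra\mathcal E\ra1\ra0,\qquad A=W\text{ or }\epsilon .
$$
Let $w$ lie above $\Sigma$. Neither $W$ nor $\epsilon$ has $G_{M_w}$-invariants. So the invariant vector of $\bar r$ maps onto $1$, and $\mathcal E$ splits at $w$.

Let $w\mid p$. The four local characters are distinct, so the plane in the flag maps onto $1$ with kernel $W^+$. Hence $\mathcal E$ splits at $w$ if $A=\epsilon$, and its class comes from $H^1(M_w,W^+)$ if $A=W$.

So far $\mathcal E$ is defined over the residue field of the valuation ring. The image $\mathcal A$ of $R'[G_{M,S}]$ under $r$ embeds in a finite free $R'$-module by the trace pairing. Thus $G_{M,S}$ acts on $\bar r$ through a continuous map to the finite-dimensional algebra $\mathcal A\otimes_{R',x}L$. Applying a suitable $L$-linear form to the cocycle of $\mathcal E$, we get a non-zero class in $H^1(G_{M,S},A)$ with the same local properties.

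If $A=\epsilon$, this class is an element of $\cO_M^\times\otimes L=\cO_F^\times\otimes L$ which is trivial at all places above $p$. Leopoldt's conjecture excludes this. So $A=W$, and the class lies in $\Sel(W)$.
\end{proof}

\section{Level raising}\label{s:LR}
The aim of this section is Proposition \ref{newform}. Let $E,M,\psi$ be as in the case $r=1$ of Theorem \ref{ThmA}. Put $V=V_pE\otimes L$, with Galois action $\rho$, and $W=V\otimes\psi$. Throughout the section we suppose that
\begin{equation}\label{absurd}
\dim H^1_{\rm f}(M,W)=1,\qquad L'(1,E_{/M},\psi)=0 .
\end{equation}

\subsection{Heegner points}
\subsubsection{Setup}
Let $X$ be the Shimura curve over $F$, with trivial central character, which the local root numbers of $(E,\psi)$ determine \cite[Ch.~1]{YZZ}. Its quaternion algebra is split above $p$. The modular parametrisations of $E$ by $X$ span a representation $\pi_E$ which satisfies (H2) for $\psi$ at every place. Choose $S$ and $\Sigma$ as in \S\ref{ss:toric}, containing the bad places of $E$ and $\psi$.

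For $v\in\Sigma$ we define an idempotent $e_v$. If $v$ is non-split, it is the projector to the $\psi^{-1}$-eigenspace of $C(F_v)$. If $v$ is split, make $M_v^\times$ diagonal. Then $e_v$ is the projector to the $\psi^{-1}$-eigenspace of $\cO_{M,v}^\times$, composed with the difference of the averages over $u(\cO_{F,v})$ and $u(\varpi_v^{-1}\cO_{F,v})$. In any Kirillov model, its image is spanned by one function supported on the units.

Let $\Phi\in\pi_E\otimes L$ be non-zero, spherical outside $S$, ordinary at $p$ and fixed by the $e_v$. Let $U$ be a level fixing $\Phi$, small at $\Sigma$ and such that the $e_v$ preserve $U$-invariants. After scaling, $\Phi$ is an $\cO$-linear combination of morphisms $X_U\ra E$ which satisfies all its Hecke relations integrally.

Let $[b]\in X_U$ be the CM point given by the fixed point of $M^\times$ and a finite adele $b$. Using the values $\Phi([b])$, the formula of \S\ref{ss:toric} defines $P(\Phi,\chi)\in E(M^{\rm ab})\otimes\cO$ for $\chi$ of finite order. By \eqref{absurd} and the Gross--Zagier formula \cite[Thm.~1.2]{YZZ}, $P(\Phi,\psi)$ is torsion.

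Let $\Delta$ be the finite torsion subgroup of $[C]/(C(\BA^p)\cap U)$, and $\Gamma\simeq\BZ_p^d$ the quotient by $\Delta$.

\subsubsection{Non-triviality}
The following is a form of the Cornut--Vatsal theorem. We recall Cornut's argument \cite{Co}, since we need it for arbitrary ramification.

\begin{prop}\label{CV}
There is a finite order character $\nu$ of $\Gamma$ such that $\chi_1=\psi\nu$ satisfies $\chi_1^2\neq1$ and $P(\Phi,\chi_1)$ is non-torsion.
\end{prop}
\begin{proof}
By Serre's open image theorem $E(M^{\rm ab})$ has finite torsion, and so it is free modulo torsion. A non-zero element of $\cO[\![\Gamma]\!]$ is non-zero at infinitely many finite order characters. So it suffices to show that the measure $\nu\mapsto P(\Phi,\psi\nu)$ is non-zero modulo torsion.

Suppose that it is zero. Then $\sum_{\delta\in\Delta}\psi(\delta)\Phi([\delta\eta_{p^m}])$ is torsion for large $m$. The elements of $\Delta$ which come from $C(\BA^p)$ form a subgroup $\Delta_0$. They come from the maximal compact subgroup of $C(\BA^p)$, which acts on $\Phi$ by $\psi^{-1}$. So we may sum only over representatives $\delta_1,\dots,\delta_k$ of $\Delta/\Delta_0$.

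By the Andr\'e--Oort theorem \cite{Ts}, an infinite set of the points $([\delta_i\eta_{p^m}])_i$ is dense in a special subvariety $Z\subset X_U^k$. No coordinate is constant on $Z$.

Suppose that coordinates $i\neq j$ are related on $Z$ by a Hecke correspondence, and put $\delta=\delta_i^{-1}\delta_j$. For infinitely many $m$ there is then $a_m\in C(F)$ such that $\eta_{p^m}^{-1}a_m\delta\eta_{p^m}$ lies in a fixed compact set. So $a_m\delta$ is bounded in $C(\BA)$ and its $p$-component tends to $1$. As $C(F)$ is discrete in $C(\BA)$, some $a_m\delta$ has trivial $p$-component. This gives $\delta\in\Delta_0$, a contradiction.

Hence $Z$ is a connected component of $X_U^k$, and $\sum_i\psi(\delta_i)\Phi(x_i)$ is constant on it. So $\Phi$ is constant on one geometric component of $X_U$, and by Galois conjugation on all of them. This contradicts $\Phi\neq0$.
\end{proof}

Let $M'$ be a ring class field, unramified outside $S$, which splits $\psi$ and $\chi_1$ and over which the points in the two sums are defined.

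\subsection{Auxiliary primes}
\subsubsection{Limits of cohomology groups}
Fix a non-principal ultrafilter on the positive integers. Limits in $n$, and the words ``for most $n$'', refer to it. Let $Q=(Q_n)$ be a sequence of sets of at most two places outside $S$. For $k=F$ or $M$, and a representation $Y$ of $G_{k,S}$ with a stable lattice $Y^\circ$, put
$$
H^1_Q(k,Y)=\Big(\varprojlim_m\ \mathop{\mathrm{ulim}}_n H^1(G_{k,S\cup Q_n},Y^\circ/p^m)\Big)\otimes_\cO L .
$$
Here $\mathrm{ulim}$ is the ultraproduct, taken of finite groups of bounded order. A class is represented by cocycles $c_n$ modulo $p^{m_n}$, with $m_n\ra\infty$. It gives a cocycle $(g_n)\mapsto\lim c_n(g_n)$ on the group of sequences in $G_k$.

Both limits are exact. So local duality, the global reciprocity law and the Greenberg--Wiles formula hold for these groups (cf.~\cite{Sw}). At a sequence of places with limiting Frobenius $\sigma$, the local $H^1$ has unramified part $Y/(\sigma-1)Y$ and quotient $Y(-1)^\sigma$. The classes unramified at $Q$ form $H^1(G_{k,S},Y)$. In this section Frobenius elements are arithmetic.

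\subsubsection{An inert prime}
The image of $\rho$ is open and $M\not\subset F(E[p^\infty])$. So there is $\sigma\in G_F\setminus G_M$ with $\rho(\sigma)=\mathrm{diag}(1,\lambda)$ and $\lambda$ of infinite order. Note that $\sigma^2\in G_{M'}$. Let $\pr:T_pE\ra\BZ_p$ be the first coordinate.

Let $c\in H^1(M',V)$ be either the Kummer class of $P(\Phi,\chi_1)$ or the restriction of a generator of $H^1_{\rm f}(M,W)$. We may arrange that in both cases
\begin{equation}\label{detect}
\pr(c(\sigma^2))\neq0 .
\end{equation}
To see this, replace $\sigma$ by $h\sigma$ with $h$ fixing $M'(E[p^\infty])$. This adds $\pr((c+c^\sigma)(h))$ to \eqref{detect}. The classes $c$ and $c^\sigma$ lie in different eigenspaces for $\Gal(M'/M)$, since $\psi^2$ and $\chi_1^2$ are non-trivial. So $c+c^\sigma\neq0$. Its restriction to these $h$ is non-zero by Sah's lemma, and its image spans $V$ by irreducibility. Finally, two non-constant affine functions from a group to $L$ can be made non-zero together.

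Choose distinct primes $q_n\notin S$, inert in $M$, whose Frobenius elements tend to $\sigma$ in $G_{F,S}$ and agree with $\sigma$ on $E[p^n]$.

\subsubsection{A split prime}
Consider a sequence of primes whose limiting Frobenius has eigenvalues $1$ and $\lambda'$ on $V$, with $\lambda'$ of infinite order. The local $H^1$ of $\ad V$ then has dimension two. The \emph{Steinberg condition} $\tr(c(\Fr)\rho(\Fr))=0$ defines a line complementary to the unramified line. Let $\Sel_Q\subset H^1_Q(F,\ad V)$ be defined by this condition at $Q$ and by the Bloch--Kato conditions at $S$.

\begin{prop}\label{adj}
One has $\Sel_Q=0$, either for $Q_n=\{q_n\}$ or for $Q_n=\{q_n,r_n\}$ with suitable primes $r_n$ split in $M$. In the second case the limiting Frobenius $\sigma'\in G_{M,S}$ of the $r_n$ satisfies $\rho(\sigma')=\mathrm{diag}(1,\lambda^2)$ and $\psi(\sigma')\neq1$.
\end{prop}
\begin{proof}
By \cite[Thm.~B]{NT}, $H^1_{\rm f}(F,\ad V)=0$. The Greenberg--Wiles formula shows that each Selmer group considered here has the same dimension as its dual. For $Q_n=\{q_n\}$ this dimension is at most one. Suppose that it is one, and let $c$ and $c'$ generate the group and its dual. Both are ramified at $(q_n)$.

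The character $\psi$ is non-trivial on the absolute Galois group of $M(E[p^\infty])$. Otherwise it would be fixed by $\Gal(M/F)$, which is a direct factor of $\Gal(M(E[p^\infty])/F)$, and we would have $\psi^2=1$. Multiplying $\sigma^2$ by a suitable element, we get $\sigma'$ with the two stated properties.

Now multiply $\sigma'$ by a sequence of elements fixing $M'(E[p^\infty])$. The group of such sequences contains the inertia at $(q_n)$, so $c$ and $c'$ are non-zero homomorphisms on it. Their images span the irreducible representations $\ad V$ and $\ad V(1)$. So we can make $c(\sigma')$ and $c'(\sigma')$ both non-zero in the $\sigma'$-coinvariants. By the Chebotarev theorem, choose $r_n$ whose Frobenius elements have the same limiting values under $\rho,\psi,c$ and $c'$.

Reciprocity against $c'$ shows that a class in the new Selmer group is unramified at $(r_n)$. It is then a multiple of $c$. But $c$ fails the Steinberg condition at $(r_n)$.
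\end{proof}

\subsection{Newforms of sign $+1$}
Let $B_n$ be the totally definite algebra obtained from that of $X$ by changing the invariants at $q_n$ and at the split real place.

\begin{prop}\label{newform}
For most $n$ there is an $\cO$-valued ordinary eigenform $\varphi^{(n)}$ on $B_n$ with the following properties.
\begin{itemize}
\item[(1)] It is spherical outside $S\cup Q_n$ and fixed by the $e_v$. At $Q_n$ it is a new vector in an unramified twist of the Steinberg representation, or in its transfer to $B_n$.
\item[(2)] The traces of its Galois representation $V_n$ tend uniformly to those of $V$, and its character $\alpha$ tends to that of $E$.
\item[(3)] The measures $P_n:\nu\mapsto P(\varphi^{(n)},\psi\nu)$ converge in $\cO[\![\Gamma]\!]$ to a non-zero element $P_\infty$ which vanishes at $\nu=1$.
\end{itemize}
\end{prop}
\begin{proof}
\emph{An eigenform modulo $p^n$.} The supersingular points of $X_U$ modulo $q_n$ are rational over the quadratic extension of the residue field. They form the double coset space of $B_n$, with maximal level at $q_n$. This identification is Hecke equivariant, and takes the reduction of $[a\eta_{p^m}]$ to the class of $a\eta_{p^m}$ for $a\in C(\BA)$ \cite[\S3]{CV}.

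Compose $\Phi$ on these points with the map to $T_pE/(\Fr^2-1)$ and then with $\pr$. We obtain a form $\varphi^\flat$ with values in $\cO/p^n$. It has the eigenvalues of $E$ and is fixed by the $e_v$. Its toric sums are the reductions of those of $\Phi$. So by \eqref{absurd} and \eqref{detect}, the limit of its measures is as in (3).

Suppose that $Q_n$ contains $r_n$. Let $\varpi\in C(F_{r_n})$ be a uniformiser at one prime of $M$ above $r_n$, and replace $\varphi^\flat$ by $\varphi^\flat-\varphi^\flat(\cdot\,\varpi)$. This multiplies the limit measure by an element of $\cO[\![\Gamma]\!]$ which is non-zero, because $\psi(\sigma')\neq1$. The two traces of the new form to maximal level at $r_n$ tend to zero, since $a_{r_n}(E)-1-\Nm(r_n)\ra0$.

The cokernel of the pair of trace maps on $\cO$-valued forms is dual to the module of $L/\cO$-valued forms fixed by both maximal compact subgroups. By strong approximation these forms factor through the reduced norm. So the cokernel is killed by $T_\ell-1-\Nm(\ell)$, for a fixed prime $\ell$ which is trivial in a suitable ray class group. This operator acts on $\varphi^\flat$ by a fixed non-zero scalar.

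In either case, a fixed multiple of $\varphi^\flat$ therefore lifts, modulo some $p^{m_n}$ with $m_n\ra\infty$, to an $\cO$-valued form $\tilde\varphi$ which is new at $Q_n$. Some value of $\tilde\varphi$ has bounded valuation. After decreasing $m_n$ we obtain a homomorphism
$$
x_n:\BT_n\ra\cO/p^{m_n}.
$$
Here $\BT_n$ is a local component of the algebra generated on these new forms by the spherical operators and the $U_v$ with $v\mid p$.

\emph{The cotangent space.} The eigenforms of $\BT_n$ have the same semisimple residual representation as $E$. So their Galois representations factor through the maximal pro-$p$ extension of $F(E[p])$ unramified outside $S\cup Q_n\cup\infty$. The Galois group of this field over $F$ has a bounded number of generators. The algebra $\BT_n$ is generated by the $U_v$ and the traces of products of distinct generators. Thus $\BT_n=\cO[\![Z_1,\dots,Z_k]\!]/J_n$, with $k$ fixed and $x_n(Z_i)=0$.

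We claim that $\Omega_{\BT_n/\cO}\otimes_{x_n}\cO/p^{m_n}$ has bounded order for most $n$. If not, there are surjective derivations $\BT_n\ra\cO/p^{m'_n}$ with $m'_n\ra\infty$. In the limit they give a first order deformation of the trace of $V$, with fixed determinant, on the group of sequences in $G_F$. As $V$ is absolutely irreducible, this is the trace of a deformation of $V$. The entries of the corresponding cocycle $c$ are fixed linear combinations of translates of the derivative of the trace. So $c\in H^1_Q(F,\ad V)$.

The class $c$ lies in $\Sel_Q$, for the following reasons.
\begin{itemize}
\item At $q\in Q_n$ one has $\tr(\Fr)^2=(1+\Nm(q))^2$ in $\BT_n$. This gives the Steinberg condition.
\item At $v\in\Sigma$ every class is unramified, since $H^0(F_v,\ad V(1))=0$.
\item At $v\mid p$, let $a$ be the unramified character defined by $U_v$. The identity
$$
(g-\epsilon a^{-1}(g))(h-a(h))=0\qquad(g,h\in G_{F_v})
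$$
can be expressed by traces, and so passes to the limit. The deformation is therefore ordinary of weight two. It is crystalline, because the unit root of $E$ is not $\pm1$.
\end{itemize}
By Proposition \ref{adj}, $c=0$. So the limit derivation kills all traces. It also kills each $U_v$, which is a simple root of a characteristic polynomial. This contradicts surjectivity and proves the claim.

\emph{An eigenform over $\cO$.} By the claim there are $F_1,\dots,F_k\in J_n$ whose Jacobian determinant at $0$ has bounded valuation. Also $F_i(0)\equiv0\bmod p^{m_n}$. Hensel's lemma gives a common root $z\in\cO^k$, which tends to $0$ with $n$.

Write $F_i=\sum_jc_{ij}(Z_j-z_j)$ and put $s=\det(c_{ij})$. Then $s(Z_j-z_j)=0$ in $\BT_n$, and $x_n(s)$ has bounded valuation. So $s\tilde\varphi$ is an eigenform, congruent to $x_n(s)\tilde\varphi$ modulo $p^{m_n}$. Apply a fixed integral multiple of $\prod e_v$ to obtain $\varphi^{(n)}$. Properties (1) and (3) hold by construction, and (2) follows from $z\ra0$ and the Chebotarev theorem.
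\end{proof}

\section{Proofs of the main theorems}\label{s:main}
\subsection{$p$-converse}
We first note that $W=V_pE\otimes\psi$ satisfies (H1) and (H3). The first follows from Serre's theorem and purity. For the second, the unit roots of $E$ are Weil numbers of absolute value greater than one, so no non-empty product of them is a root of unity. The restriction to $\BQ_p^\times$ of a choice of characters therefore detects its total weight, and then whether it is $(W^+)_w$ or $(1)_w$.

For the same reasons $H^1(M_w,W)=0$ for $w\nmid p$, and $\Sel(W)=H^1_{\rm f}(M,W)$.

\begin{proof}[Proof of Theorem \ref{ThmA}]
\emph{Rank zero.} The root number is $+1$. By the Tunnell--Saito theorem, $E$ transfers to a representation $\pi$ satisfying (H2) on a totally definite algebra $B\supset M$ split above $p$. Suppose that $L(1,E_{/M},\psi)=0$. By Waldspurger's formula \cite[Thm.~1.4]{YZZ}, the toric period against $\psi$ vanishes on all of $\pi$. Theorem \ref{zero} then gives $H^1_{\rm f}(M,W)\neq0$.

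\emph{Rank one.} Suppose \eqref{absurd}, and take $\varphi^{(n)}$ as in Proposition \ref{newform}. Identify $\cO[\![\Gamma]\!]$ with a power series ring, and restrict to a line through the origin on which $P_\infty$ is non-zero. Let $e\geq1$ be its order of vanishing at the origin on this line.

The constant coefficient of $P_n$ tends to $0$, and its $e$-th coefficient has bounded valuation. By the Newton polygon, $P_n$ has a zero $\nu_n$ tending to the trivial character, of degree at most $e$ over $L$. Enlarge $L$ to contain these zeros, and put
$$
\chi_n=\psi\nu_n,\qquad W_n=V_n\otimes\chi_n .
$$
As $V$ is absolutely irreducible, the $W_n$ converge uniformly to $W$ in suitable bases of stable lattices $W_n^\circ$.

We apply Theorem \ref{zero} to $(\varphi^{(n)},\chi_n)$, with $S\cup Q_n$ in place of $S$. Irreducibility, (H3), and (H1) at $\Sigma$ hold for most $n$ by continuity. At a place of $Q_n$, Frobenius acts on the inertia invariants of $W_n$ by a scalar tending to $\lambda^2$ times a root of unity. So (H1) holds there too.

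Being a character of $\Gamma$, $\nu_n$ is trivial on the maximal compact subgroup of $C(\BA^p)$. So $\varphi^{(n)}$ is a $\chi_n^{-1}$-eigenvector of $C(F_v)$ at every non-split $v\nmid p$. This gives (H2), which is automatic at split places.

At each $v\nmid p$ the space of $\chi_n^{-1}$-equivariant toric functionals is a line, and $\varphi^{(n)}$ is a test vector for it. This is clear at non-split places, and is the theory of new vectors at split places outside $S$. At split places in $\Sigma$ it follows from the definition of $e_v$, because by (H1) the local $L$-factor has no pole at the centre. Since $P(\varphi^{(n)},\chi_n)=0$, the functional $P(\cdot,\chi_n)$ vanishes on all prime-to-$p$ translates. Hence $\Sel(W_n)\neq0$ for most $n$.

Choose a class in $\Sel(W_n)$ which is primitive in the cohomology of $W_n^\circ$ modulo torsion. The reductions of these classes define a non-zero $b\in H^1_Q(M,W)$. We examine it locally.
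\begin{itemize}
\item At $w\mid p$ the torsion in the $H^1$ of the quotient lattices has bounded order, since $W^-\neq1$. So $b$ is a Bloch--Kato class there.
\item At the places above $\Sigma$ the local cohomology vanishes. The same holds above $(r_n)$, because $\psi(\sigma')\neq1$ and $\lambda$ has infinite order.
\item At $q_n$, $W_n$ is the ramified extension of $1$ by $\epsilon$, so $H^1(M_{q_n},W_n)=0$. Our class therefore has torsion image in $\Hom(G_{M_{q_n}},\cO)$, and so has zero image. The projections to the trivial quotient tend to $\pr$. Thus $\pr(b)$ vanishes on the Frobenius of $M$ at $(q_n)$.
\end{itemize}

Pair $b$ with the generator of $H^1_{\rm f}(M,W^\vee(1))$. This generator is the conjugate by $\sigma$ of a generator of $H^1_{\rm f}(M,W)$, and so is non-zero at $(q_n)$ by \eqref{detect}. The reciprocity law shows that $b$ is unramified at $(q_n)$. So $b$ is a non-zero element of $H^1_{\rm f}(M,W)$ with $\pr(b(\sigma^2))=0$, which contradicts \eqref{detect}.

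Hence $L'(1,E_{/M},\psi)\neq0$. Since the root number is $-1$, the order of vanishing is one.
\end{proof}

\subsection{Goldfeld's conjecture}
\subsubsection{Selmer coranks}
We use the following case of Smith's distribution theorem \cite[Part II, Thm.~2.14 and \S3]{Sm}.

\begin{thm}\label{Smith}
Let $E$ be an elliptic curve over a number field $K$ with $\Gal(K(E[2])/K)\simeq S_3$. Then for a density one subset of $t\in K^\times/(K^\times)^2$,
$$
\corank_{\BZ_2}\Sel_{2^\infty}(E^{(t)}_{/K})\le1 .
$$
\end{thm}

We also use a parity theorem of T.~and V.~Dokchitser \cite{DD}, which builds on work of Kramer and Tunnell. For an elliptic curve over a number field $k$ and a quadratic extension $k'/k$, the root number over $k'$ is $-1$ raised to the $2^\infty$-Selmer corank over $k'$.

\subsubsection{Ring class characters of order four}
\begin{proof}[Proof of Theorem \ref{ThmB}]
The curve $E$ has no CM. Otherwise $2$ would split in the CM field, and the image of Galois on $E[2]$ would be a $2$-group. Leopoldt's conjecture holds for $F$.

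Write $K=F(\sqrt D)$. For $t\in K^\times$ put $M_t=F(\sqrt{Dt\bar t})$. This is a CM extension of $F$, since $t\bar t$ is totally positive.

The classes $t$ for which $t\bar t$ lies in a given class of $F^\times/(F^\times)^2$ have density zero. Indeed, for these the product of the norms of the ramified primes is a square up to a bounded factor. So $O(X^{1/2+\varepsilon})$ of them have this product at most $X$, out of $\gg X$ classes in all. The field $F(E[2^\infty])$ contains only finitely many quadratic extensions of $F$. So we may assume that $t\bar t$ is not a square and that $M_t\not\subset F(E[2^\infty])$.

Then $K(\sqrt t,\sqrt{\bar t})/F$ is dihedral of order eight, and it is cyclic over $M_t$. Let $\psi$ be a faithful character of this cyclic group, and $\chi_t$ the quadratic character of $K(\sqrt t)/K$. Both induce to the two-dimensional irreducible representation:
$$
\mathrm{Ind}_K^F\chi_t\simeq\mathrm{Ind}_{M_t}^F\psi .
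$$
Its determinant is the quadratic character of $M_t/F$. So $\psi$ is trivial on the ideles of $F$, and is a ring class character of order four. By Artin formalism and Shapiro's lemma,
$$
L(s,E^{(t)}_{/K})=L(s,E_{/M_t},\psi),\qquad
r:=\corank_{\BZ_2}\Sel_{2^\infty}(E^{(t)}_{/K})=\dim H^1_{\rm f}(M_t,V_2E\otimes\psi).
$$
Likewise $\rank_\BZ E^{(t)}(K)$ is the multiplicity of $\psi$ in $E(M_t^{\rm ab})\otimes\BC$.

Apply the parity theorem to $E$ for the extensions $K(\sqrt t)/K$ and $K/F$, and take the quotient. This shows that $E^{(t)}_{/K}$ has root number $(-1)^r$. By Theorem \ref{Smith} we may assume that $r\le1$. Theorem \ref{ThmA} with $p=2$ now gives
$$
\ord_{s=1}L(s,E^{(t)}_{/K})=r .
$$
If $r=1$, the Gross--Zagier formula gives a non-torsion Heegner point in the $\psi$-eigenspace. So in both cases $\rank_\BZ E^{(t)}(K)\geq r$. The rank is at most the Selmer corank $r$, so equality holds and $\Sha(E^{(t)}_{/K})[2^\infty]$ is finite.
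\end{proof}

\begin{remark}\label{last}
\begin{itemize}
\item[(i)] The root number of $E^{(t)}_{/K}$ depends only on the classes of $t$ at the bad places of $E$. It changes sign under the unramified quadratic twist at a place of multiplicative reduction. If $E_{/K}$ has such a place, then each of the ranks $0$ and $1$ occurs with positive lower density. The two proportions need not be equal (cf.~\cite{KMR}).
\item[(ii)] For the twists of rank one above, the whole Tate--Shafarevich group is finite, by Nekov\'a\v{r}'s form of Kolyvagin's theorem \cite{Ne}.
\item[(iii)] The hypothesis that $F$ be abelian enters only through Leopoldt's conjecture at $2$.
\end{itemize}
\end{remark}

\end{document}
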